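\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\newcommand\defn[1]{{\bf #1}}
\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\Gm{{{\mathbb G}_m}}
\newcommand\calC{{\mathcal C}}
\newcommand\calE{{\mathcal E}}
\newcommand\calO{{\mathcal O}}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\pagestyle{plain}

\title{Dual complexes of maximal anticanonical divisors are spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Let $D$ be an anticanonical simple normal crossings divisor, with a point
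  stratum, on a smooth complex projective variety. We prove that its dual
  complex is homeomorphic to a sphere. This folklore conjecture was known
  up to dimension five. More generally, if $(X,D)$ is a maximal log canonical
  pair with $X$ $\QQ$-factorial, $K_X+D\sim 0$ and $X\setminus D$ smooth,
  then the dual complex is the quotient of a sphere by a finite orthogonal
  group. We minimize a sum of theta functions over the positive part of the
  mirror. At the minimum, wall-crossing becomes a random walk, whose averages
  identify the skeleton with $\RR^n/G$.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Fix a smooth complex projective variety $X$ of dimension $n$, and a simple
normal crossings divisor (sncd) $D\subset X$. The \defn{dual complex}
$\Delta(D)$ has one $k$-simplex for each stratum cut out by $k+1$ components
of $D$. Call $D$ \defn{maximal} if some stratum is a point, i.e.\ if
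$\dim\Delta(D)=n-1$. These definitions extend to log canonical pairs, and the
resulting complex is a crepant birational invariant up to PL homeomorphism
\cite{dFKX}.

For general $D$ the topology of $\Delta(D)$ is arbitrary. For anticanonical
$D$ one keeps finding spheres. The boundary of a toric variety gives one. So do
the resolutions of Richardson varieties in $G/B$ studied by Knutson \cite{Kn},
where the complexes are subword complexes and order complexes of Bruhat
intervals, and are recognized as spheres combinatorially. As Knutson points
out, there is a folklore conjecture behind this. It is the logarithmic form of
a conjecture of Kontsevich and Soibelman \cite{KS}, and is sometimes called the
algebro-geometric Poincar\'e conjecture. Koll\'ar and Xu
\cite[Question 4]{KX} ask whether the dual complex of any log Calabi--Yau pair
is the quotient of a sphere by a finite orthogonal group. They prove this for
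$n\leq 4$, and for sncds with $n\leq 5$. For a maximal anticanonical sncd with
$n\geq 3$ they show that $\Delta(D)$ is a simply connected rational homology
sphere, but their methods do not see torsion in its homology. Later work has
treated pairs with additional structure \cite{Ma,MM}.

In this paper we prove the conjecture for maximal sncds in every dimension.

\begin{Theorem}\label{thm:sphere}
  Let $D$ be a maximal anticanonical sncd on a smooth complex projective
  variety of dimension $n$. Then $\Delta(D)$ is homeomorphic to $S^{n-1}$.
\end{Theorem}

We deduce it from a statement that allows singularities along $D$.

\begin{Theorem}\label{thm:quotient}
  Let $(X,D)$ be a maximal $\QQ$-factorial projective log canonical pair of
  dimension $n$, with $D$ reduced, $K_X+D\sim 0$, and $X\setminus D$ smooth.
  Then its dual complex is bi-Lipschitz homeomorphic to $S^{n-1}/G$ for some
  finite group $G\leq O(n)$.
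\end{Theorem}

The group is needed, even when $X$ has only orbifold points. For example,
divide $(\PP^1)^5$ and its toric boundary by
$(x,y_1,\ldots,y_4)\mapsto(-x,y_1^{-1},\ldots,y_4^{-1})$. The interior stays
smooth, and the dual complex is the suspension of $\RR\PP^3$.

Let $B$ be the cone over the dual complex. It has an integral affine structure
away from codimension two, whose monodromy is usually infinite. We correct
this structure to one with finite monodromy, using the mirror algebra. That
algebra has a basis of theta functions $\theta_q$, $q\in B(\ZZ)$, and each
general point of $B$ provides expansions of them as Laurent series with
nonnegative coefficients. The proof has three main steps.
\begin{itemize}
\item We evaluate at the nonnegative character that minimizes a sum of theta
  functions. This turns each expansion into a probability measure on
  exponents. Crossing a wall adds to each exponent a sum of independent
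  random vectors.
\item The walls may be dense, and the random vectors might have heavy tails.
  A divergence inequality, together with finite generation of the algebra,
  shows that their means are nevertheless summable.
\item For large $q$, the law of large numbers replaces each wall by a linear
  map. The limiting measure has an atom, which has only finitely many places
  to go. So these linear maps have finite holonomy $G$.
\end{itemize}
The case to keep in mind is that of a torus modulo $G$. There the $\theta_q$
are orbit sums of monomials, and the measures are uniform on $G$-orbits.

In \S\ref{sec:affine} we pass to an affine variety with a suitable rational
curve, at the cost of replacing $B$ by $B\times\RR^K$. In \S\ref{sec:theta} we
recall the mirror algebra and derive its local expansions. The three steps
above occupy \S\ref{sec:character}, \S\ref{sec:moments} and
\S\ref{sec:develop}. In \S\ref{sec:proofs} we remove the factor $\RR^K$, prove
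both theorems, and say what remains open.

\subsection{Attributions}

The substantial inputs are the birational models and the theorem on
fundamental groups of Koll\'ar--Xu \cite{KX}; the mirror algebra of
Keel--White--Yu \cite{KWY}, which extends that of Keel--Yu \cite{KY}; the
existence of very free curves in smooth loci of Fano varieties
\cite{Xu,JLR,CT,VF}; and the theorem of Mikha\^ilova and Lange on rotation
groups \cite{La}. Each is stated where it is used. The papers
\cite{KWY,Xu,JLR,CT,VF} are preprints.

Local expansions and wall-crossing come from \cite{GHK,GS,KY}, and
proposition \ref{prop:local} only puts them in the form we need. For a Laurent
polynomial, the minimum in \S\ref{sec:character} is Galkin's conifold point
\cite{Ga}. The use of extreme points in lemma \ref{lem:exists} is the
Vershik--Kerov ring argument. Proposition \ref{prop:balance} borrows from
Jouanolou's trick and from the elementary modifications of \cite{GHS}. Our
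developing map is analogous to Thurston's embedding of measured laminations by
differentials of length \cite{Th}.

\section{Affine models, and rational curves on them}\label{sec:affine}

Both theorems are trivial for $n=1$, so assume $n\geq2$.

\subsection{Skeleta}

By a \defn{log Calabi--Yau variety} we mean a smooth quasiprojective $U$ with a
nowhere vanishing logarithmic volume form $\omega$, whose powers span the
logarithmic pluricanonical forms. Compactifications are projective. In an snc
compactification, a boundary component is \defn{essential} if $\omega$ has a
pole along it, and a \defn{corner} is a point where $\dim U$ essential
components meet. We always assume that there is a corner.

The \defn{skeleton} $\Sk(U)$ is the cone over the dual complex of the essential
components, regarded as a set of monomial valuations. It depends only on the
function field and $\omega$, as do its integer points and its piecewise linear
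structure. In particular $\Sk(U\times\Gm^K)=\Sk(U)\times\RR^K$. If $U$ is
affine then its boundary supports a big divisor, so by \cite{BCHM} it has a dlt
compactification with trivial log canonical class.

\subsection{Passing to an affine model}\label{ssec:KX}

Let $(X,D)$ be as in theorem \ref{thm:quotient}. As $X$ is $\QQ$-factorial, a
dlt modification does not change $X\setminus D$. By \cite[Theorem 49]{KX} there
is a crepant birational map $(X,D)\dashrightarrow(\bar X,\bar D)$ to another
log Calabi--Yau pair, and a morphism $\bar X\to Z$, such that
\begin{itemize}
\item $\bar D$ is the support of an effective relatively ample divisor,
\item every log canonical center dominates $Z$, and
\item the inverse map is an open immersion on $U:=\bar X\setminus\bar D$.
\end{itemize}
By maximality $Z$ is a point. So $U$ is an affine log Calabi--Yau variety, and
$\Sk(U)$ is the cone over the dual complex of $(X,D)$.

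\subsection{Balancing a curve}

Let $(Y,\partial Y)$ be an snc compactification of a log Calabi--Yau variety
$U$. An \defn{essential curve} is a map $f\colon\PP^1\to Y$ that meets $U$ and
avoids the inessential components. Its \defn{punctures} are the points of
$f^{-1}(\partial Y)$, and each has a contact order in $\Sk(U)(\ZZ)$. The bundle
$\calE_f:=f^*T_Y(-\log\partial Y)$ has degree $0$. Call
$h^0(\calE_f(-1))=h^1(\calE_f(-1))$ the \defn{defect} of $f$, and call $f$
\defn{balanced} if the defect is $0$, i.e.\ if $\calE_f$ is trivial.

\begin{Proposition}\label{prop:balance}
  Let $U$ be as in \S\ref{ssec:KX}. For some $K$, there is an affine log
  Calabi--Yau variety $U^\sharp$ containing $U\times\Gm^K$ as a dense open
  set, with the same volume form, and an snc compactification of $U^\sharp$
  carrying a balanced curve through a corner.
\end{Proposition}

\begin{proof}
  Suppose that some transverse punctures of an essential curve $f$ have been
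  declared \defn{movable}. Let $\calE_f^+\supseteq\calE_f$ be the bundle that
  equals $f^*T_Y$ near them and $\calE_f$ elsewhere. The sequence
  $0\to\calE_f\to\calE_f^+\to\bigoplus_b\CC_b\to0$ assigns to each movable
  puncture $b$ a class $[b]\in H^1(\calE_f(-1))$, up to scale. Call $f$
  \defn{flexible} if these classes span, i.e.\ if $H^1(\calE_f^+(-1))=0$.

  {\em Step 1: there is a flexible curve through a corner.}
  Let $(X',D')$ be a $\QQ$-factorial dlt modification of $(\bar X,\bar D)$. Then
  $X'\setminus D'=U$, and $D'$ is the support of a nef and big divisor $F$.
  The pair $(X',D'-\epsilon F)$ shows that $X'$ is of Fano type, so it has a
  birational contraction to a klt Fano variety \cite{BCHM}. The smooth locus of
  a klt Fano variety contains a very free rational curve
  (\cite[Theorem 1.1]{Xu} with \cite[Lemma 5.2]{JLR}; see also
  \cite[Corollary 6.2]{CT}). A general such curve avoids any given set of
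  codimension two, so it lifts to the smooth locus of $X'$. A smooth
  quasiprojective variety with a very free curve has one through each point
  \cite[Theorem 1.1]{VF}.

  So take a very free $f$ in the smooth locus of $X'$, with $f(a_0)$ a point
  stratum of $D'$, and general subject to this. It is transverse to each branch
  of $D'$ at $a_0$. Elsewhere it meets $D'$ transversally, at smooth points
  \cite[II.3]{Ko}. Resolve $(X',D')$ away from the curve, and declare all
  punctures but $a_0$ movable. Then $\calE_f^+=f^*T(-a_0)$ is globally
  generated, so $f$ is flexible.

  It remains to show that if a flexible curve through a corner has defect
  $c>0$, then we can enlarge $U$ so as to get one of smaller defect. The
  deformations of $f$ that move the movable punctures are unobstructed, and
  $\calE_f^+$ is globally generated. So we may assume that each movable puncture
  maps to a general point of its boundary component; this does not raise the
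  defect. Pick a movable $b$ with $[b]\neq0$, and let $P$ be the component
  through $f(b)$.

  {\em Step 2: the enlargement.}
  Let $Y_1$ be the blowup of $Y\times{\mathbb A}^1_t$ along $P\times0$. Its
  exceptional divisor is essential for $U\times\Gm$. Choose generators $f_i$ of
  $\calO(U)$, so many that the functions $t^{-\ord_Pf_i}f_i$ generate the
  function field of that divisor. Let $A$ be the normalization of
  $\Spec\CC[t,\,t^{-\ord_Pf_i}f_i]$. Then $\{t\neq0\}\subset A$ is
  $U\times\Gm$, and $Y_1\dashrightarrow A$ is an isomorphism at the generic
  point of the exceptional divisor. Let $A^\circ$ be a common open neighborhood
  of that point, meeting no other boundary divisor. Choose generators
  $h_1,\ldots,h_k$ of the ideal of $\{t=0\}\setminus A^\circ$ in $A$, so many
  that their differentials span the cotangent spaces of $A^\circ$. Put
  $$ g:=1+\sum_j s_jh_j,\qquad
  U':=\{tx=g\}\subset A\times(\Gm^k)_s\times{\mathbb A}^1_x. $$
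  This is affine, and its locus $t\neq0$ is $U\times\Gm^{k+1}$. Where $t=0$,
  some $h_j$ is nonzero. So we are over $A^\circ$, and $t,g$ are part of a
  system of local coordinates on $A^\circ\times\Gm^k$. Hence $U'$ is smooth.
  Since $\frac{dt}t\wedge dg=dt\wedge dx$, the volume form extends without zeros
  or poles. So $U'$ is log Calabi--Yau.

  Moreover $U'$ is open in the variety obtained from $Y\times(\PP^1)^{k+1}$ by
  blowing up first $P\times\{t=0\}$ and then the closure of $\{t=g=0\}$. So it
  has an snc compactification that agrees with $Y\times(\PP^1)^{k+1}$ away from
  $t=0$.

  {\em Step 3: lifting the curve.}
  Let $u$ be a coordinate on $\PP^1$, finite at the punctures, and let $a'$ be
  a finite point that is not a puncture. Lift $f$ by
  $$ t=t^0\,\frac{u-b}{u-a_0},\qquad s_j=s_j^0\,\frac{u-a_0}{u-a'}. $$
  For general $t^0$, the map $(f,t)$ sends $b$ into $A^\circ$. Choose the $s_j^0$
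  general subject to $g$ vanishing at $b$. We obtain an essential curve $f'$ for
  $U'$, which sends $b$ into $U'$ and $a_0$ to a corner.

  Let $\calE_1$ be the bundle that equals $\calE_f\oplus\calO^{k+1}$ away from
  $b$, and the pullback of $T(A^\circ\times\Gm^k)$ near $b$. It contains
  $\calE_f\oplus\calO^{k+1}$ with colength one, and the corresponding class is
  $[b]$. Hence
  $$ H^0(\calE_1(-1))=H^0(\calE_f(-1)),\qquad
  H^1(\calE_1(-1))=H^1(\calE_f(-1))/\CC[b]. $$
  The bundle $\calE_{f'}$ is the kernel of $dg-x\,dt\colon\calE_1\to\CC_b$. As
  $c>0$, some section $v$ of $\calE_f(-1)$ is nonzero at $b$. The kernel of
  $(\calE_f\oplus\calO^{k+1})|_b\to\calE_1|_b$ is a line on which $dt/t\neq0$. So
  $v(b)$ gives a nonzero tangent vector with $dt=ds_j=0$, and
  $(dg-x\,dt)(v)=\sum s_j\,dh_j(v)$ is nonzero by the generality of the $s^0_j$.
  Therefore $H^1(\calE_{f'}(-1))\cong H^1(\calE_1(-1))$. This has dimension
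  $c-1$, and is spanned by the classes of the remaining movable punctures.
\end{proof}

\section{Theta functions and their local expansions}\label{sec:theta}

From here through \S\ref{sec:develop}, $U$ is an affine log Calabi--Yau variety
with a balanced curve through a corner, $n=\dim U$, and $B=\Sk(U)$. The goal is
theorem \ref{thm:develop}, which says that $B\cong\RR^n/G$.

\subsection{Convex functions}\label{ssec:convex}

A dlt compactification gives $B$ a fan $\Sigma$. Call its cones of codimension
one \defn{slabs}. The fan is pure of dimension $n$, each slab lies in two maximal
cones, and the maximal cones containing a given cone are connected through slabs
\cite{KX,GS}. The complement $B^\circ$ of the cones of codimension two is an
integral affine manifold. Write $\Lambda$ for its lattice of integral tangent
vectors, and $\vol$ for its volume.

For $0\neq f\in\calO(U)$ let $\psi_f(v):=-v(f)$, a piecewise linear function on
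$B$. Let $\calC$ be the set of functions obtained from these by sums and maxima.
Since $U$ is affine, every rational function is a ratio of regular ones, and
some member of $\calC$ is positive away from $0$. So we can choose nonnegative
$\psi_1,\ldots,\psi_s\in\calC$ such that $\Psi=(\psi_j)$ embeds $B$ in $\RR^s$.
We arrange that one $\psi_j$ has a summand $\psi_f$, with $f$ vanishing on a
general hyperplane section of the compactification used in theorem
\ref{thm:KWY} below. Refine $\Sigma$ so that $\Psi$ is linear on each cone, and
put
$$ \varphi:=\sum_j\psi_j,\qquad
|m|:=\sum_j|d\psi_j(m)|\quad\text{for a tangent vector }m. $$
We metrize $B$ using $\Psi$.

A point of $B$ is \defn{generic} if it lies on no rational hyperplane of a
maximal cone containing it. A generic point {\em of} a rational hyperplane $H$ is
one lying on no other. Such a point $x$ has two sides $x^+,x^-$, and we write
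$\xi$ for the primitive integral covector that vanishes on $H$ and is positive
on the side $x^+$. A \defn{site} is a generic point of $B$, or one side of a
generic point of a rational hyperplane. Each $\psi\in\calC$ has a differential
$d\psi_x$ at each site $x$.

\subsection{The mirror algebra}

We collect what we need from \cite{KWY}, in the case of a smooth affine variety,
with all the curve class parameters set to $1$. For $U$ containing a torus these
results are in \cite{KY}.

\begin{Theorem}[Keel--White--Yu]\label{thm:KWY}
  The space $R=\bigoplus_{q\in B(\ZZ)}\RR\,\theta_q$ is a finitely generated
  commutative algebra, depending only on $U$, with $\theta_0=1$ and
  $\theta_p\theta_q=\sum_rc_{pq}^r\theta_r$ as follows.
  \begin{enumerate}
  \item The $c_{pq}^r$ are nonnegative integers. If $p,q$ lie in one cone of the
    fan of some snc compactification, then $c_{pq}^{p+q}\geq1$.
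  \item The number $c_{pq}^r$ counts twice-punctured analytic disks in $U$. Each
    has a \defn{spine}, made of two piecewise linear \defn{legs} in $B^\circ$
    with integral velocities. They leave a point $v$ with velocities summing to
    $r$, and their eventual velocities are $p$ and $q$. One can take for $v$ any
    generic point close enough to the ray of $r$.
  \item For disks of bounded degree there is a finite set of rational
    hyperplanes, the \defn{walls}, which we take to include the slabs. A leg
    bends only where it crosses a wall, and its change in velocity is tangent to
    that wall. Every spine without bends occurs, and it is counted exactly once
    if it meets no wall.
  \item Each $\psi_f$ is convex along each leg, and
    $\psi_f(p)+\psi_f(q)-\psi_f(r)$ is the number of zeros of $f$ on the disk.
  \item Let $\tr$ denote the coefficient of $\theta_0$. Then
    $\tr(\theta_{q_1}\cdots\theta_{q_N})$ is the number of maps to $U$ from a
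    fixed general $N$-punctured $\PP^1$, with contact orders $q_i$, that send a
    further general point to a general point of $U$.
  \end{enumerate}
\end{Theorem}

Part (5) is the case $r=0$ of the definition of the structure constants in
\cite[\S1]{KWY}. There the cap attached to a disk is tropically constant, so the
disk closes up to a rational curve in $U$.

Call $\varphi(p)+\varphi(q)-\varphi(r)$ the \defn{deficiency} of the term
$\theta_r$ in $\theta_p\theta_q$. By (4) it is nonnegative, and by our choice of
the $\psi_j$ it bounds the degree of the disks. If it is at most $d$, then
\begin{equation}\label{eq:near}
  \Psi(r)=\Psi(p)+\Psi(q)+O(d),
\end{equation}
and the derivative of $\Psi$ along the $p$-leg is everywhere $\Psi(p)+O(d)$.

\subsection{Local expansions}

Say that $p\in B(\ZZ)$ is \defn{far along} $x$ if $p$ is large enough, and its
direction is close enough to that of $x$, for the bounds at hand. For a series
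$a=\sum a_mz^m$ at a point of $H$, write $a^{[k]}$ for the part with $\xi(m)=k$.

\begin{Proposition}\label{prop:local}
  For each site $x$ there is a ring homomorphism
  $\theta_q\mapsto\theta_{q,x}=\sum_{m\in\Lambda_x}c_m(q,x)z^m$ to formal Laurent
  series, with $c_m(q,x)\in\ZZ_{\geq0}$, such that:
  \begin{enumerate}
  \item For generic $x$ and $p$ far along $x$, we have
    $c_m(q,x)=c_{pq}^{p+m}$. As a function of $x$, this is constant on the
    chambers of a finite set of walls. If $q$ is in the maximal cone of $x$, then
    $c_q(q,x)\geq1$.
  \item If $c_m(q,x)\neq0$ then $d\psi_x(m)\leq\psi(q)$ for all $\psi\in\calC$.
    In particular
    \begin{equation}\label{eq:pointed}
      |m|\leq2\varphi(q)-d\varphi_x(m).
    \end{equation}
  \item If $m$ lies in the maximal cone of the generic point $x$, then
    $c_m(q,x+tm)=\delta_{mq}$ for large $t$.
  \item At each generic point $x$ of a rational hyperplane $H$ there is a series
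    $f=f_x$, with nonnegative coefficients, constant term at least $1$, and
    exponents tangent to $H$, such that for all $q$ and all $k\geq0$,
    $$ \theta_{q,x^-}^{[k]}=\theta_{q,x^+}^{[k]}\,f^k,\qquad
    \theta_{q,x^+}^{[-k]}=\theta_{q,x^-}^{[-k]}\,f^k. $$
    If $\xi(m)=k$ and $w$ is an exponent of $f^k$, then
    $d\psi_{x^-}(m+w)\leq d\psi_{x^+}(m)$ for all $\psi\in\calC$.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  Fix $d$, and write $\equiv$ for equality modulo terms of deficiency greater
  than $d$. There are then finitely many walls. In a thin cone around $x$ the
  only possible one is $H$, and there is none if $x$ is generic.

  Let $p,p'$ be far along $x$. By \eqref{eq:near} and the estimate after it, every
  spine for $\theta_p\theta_{p'}$ stays in the thin cone. So its bends are tangent
  to $H$, the value of $\xi$ on the velocity of each leg is constant, and
  \begin{equation}\label{eq:graded}
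    \text{every term $\theta_r$ of $\theta_p\theta_{p'}$ has }\xi(r)=\xi(p)+\xi(p').
  \end{equation}
  If $p,p'$ are on the same closed side of $H$, take $v$ on that side. Then the
  legs meet no wall, so
  \begin{equation}\label{eq:mult}
    \theta_p\theta_{p'}\equiv\theta_{p+p'}.
  \end{equation}

  Now let $q$ be arbitrary. Take $p$ far along $x$, and far from $H$ on the side
  of the site. By \eqref{eq:near}, $\theta_p\theta_q\equiv\sum c_m\theta_{p+m}$
  with $m$ bounded. Multiplying by $\theta_{p'}$ and using \eqref{eq:mult} shows
  that $p$ and $p+p'$ give the same $c_m$. So $c_m$ does not depend on $p$, and we
  call it $c_m(q,x)$. Its deficiency is $\varphi(q)-d\varphi_x(m)$. The same
  argument shows that it is locally constant off the walls. With theorem
  \ref{thm:KWY}(1), this gives (1).

  Part (2) is the inequality $\psi(p+m)\leq\psi(p)+\psi(q)$. It shows that only
  finitely many terms have deficiency at most $d$, so the series can be
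  multiplied. The identity
  $(\theta_p\theta_q)\theta_{q'}=\theta_p(\theta_q\theta_{q'})$ then says that we
  have a homomorphism. In (3), the $p$-leg is straight, so the $q$-leg starts with
  velocity $m$. From $x+tm$ with $t$ large it meets no wall, so $q=m$ and the count
  is $1$.

  For (4), let $p$ be far along $x$. By \eqref{eq:mult},
  $\theta_{p,x^\pm}\equiv z^p$ when $\pm\xi(p)\geq0$. If $\xi(p)=1$, then by
  \eqref{eq:graded} $\theta_{p,x^-}\equiv z^pf$ for some $f$ with exponents tangent
  to $H$. The unbent spine contributes to its constant term. Multiplying by
  elements $\theta_{p'}$ with $\xi(p')=0$ shows that $f$ is independent of $p$. Let
  $d\to\infty$ to define the whole series. By \eqref{eq:mult},
  $\theta_{r,x^-}\equiv z^rf^k$ for $r$ far along $x$ with $\xi(r)=k\geq0$.

  Take $\xi(p)=0$, and write $\theta_p\theta_q\equiv\sum c^r_{pq}\theta_r$. These $r$
  are far along $x$, with $\xi(r)$ bounded. Expand at $x^+$ and at $x^-$, and compare
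  the parts of degree $k$. This gives the first formula. By symmetry the second
  holds, with some series $f'$. The two expansions of any element agree in degree
  $0$, and applying this to $\theta_p\theta_{p'}$ with $\xi(p)=1=-\xi(p')$ gives
  $f'=f$. The last inequality is (2), applied to $\theta_{r,x^-}\equiv z^rf^k$.
\end{proof}

If $H$ is not a slab, then $\Psi$ is linear across it. So each exponent $w$ of $f$
has $d\psi_j(w)\leq0$ for all $j$, i.e.
\begin{equation}\label{eq:inward}
  |w|=-d\varphi(w).
\end{equation}

\section{The smallest positive character}\label{sec:character}

Choose a finite set $Q\subset B(\ZZ)$ containing $0$ and generators of the integer
points of each cone, such that the $\theta_q$, $q\in Q$, generate $R$. Put
$$ W:=\sum_{q\in Q}\theta_q. $$
By theorem \ref{thm:KWY}(1), each $\theta_r$ occurs with coefficient at least $1$
in a power $W^{O(\varphi(r))}$. A \defn{nonnegative character} is a homomorphism
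$R\to\RR$ that is nonnegative on every $\theta_q$. For a real covector $y$ at a site
$x$, write
$$ \theta_{q,x}(y):=\sum_mc_m(q,x)e^{\langle y,m\rangle}\in[0,\infty]. $$
If $W_x(y)<\infty$, then $\theta_q\mapsto\theta_{q,x}(y)$ is a nonnegative
character. We do not yet know that this ever happens.

\begin{Lemma}\label{lem:exists}
  Nonnegative characters exist, and some one of them minimizes the value on $W$.
\end{Lemma}

\begin{proof}
  We first show that $\tr(W^N)\leq C^N$ for some $C$. Embed $U$ in affine space. A
  map counted in theorem \ref{thm:KWY}(5), with all $q_i\in Q$, is given by rational
  functions with poles of bounded order at $N$ fixed points. These have $O(N)$
  coefficients, subject to equations of bounded degree. By B\'ezout's theorem it
  suffices to see that all solutions are isolated. Let $f$ be a general member of a
  component of the solution set. Since the prescribed point of $U$ is general, $f$
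  lies in a dominant family of maps with fixed domain and contact orders. So
  $f^*T_Y(-\log\partial Y)$ is globally generated. Its degree is at most $0$, so it
  is trivial, and $f$ has no deformation fixing the point.

  For $\lambda>C$, consider the linear functionals $\ell$ on $R$ with $\ell(1)=1$ and
  $0\leq\ell(W\theta_q)\leq\lambda\,\ell(\theta_q)$ for all $q$. They form a compact
  convex set. It contains a multiple of $a\mapsto\sum_N\lambda^{-N}\tr(aW^N)$, and it
  is preserved by $\ell\mapsto\ell(W\,\cdot\,)/\ell(W)$. By the Schauder--Tychonoff
  theorem, some member satisfies $\ell(W\,\cdot\,)=\lambda'\ell$. Take an extreme
  point of the set of members satisfying this equation. In
  $\lambda'\ell=\sum_{q\in Q}\ell(\theta_q\,\cdot\,)$ each summand is a nonnegative
  solution of the same equation, so is proportional to $\ell$. Hence $\ell$ is
  multiplicative.

  Finally, the nonnegative characters with $W\leq\lambda$ form a compact set.
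\end{proof}

Fix a minimizing character $\chi$.

\begin{Proposition}\label{prop:y}
  \begin{enumerate}
  \item At each site $x$ the function $W_x$ has a unique minimizer $y_x$, and
    $\theta_{q,x}(y_x)=\chi(\theta_q)$ for all $q$.
  \item There is a continuous homogeneous function $h$ on $B$, locally convex on
    $B^\circ$, whose differential at each site $x$ is $y_x$. It satisfies
    $\chi(\theta_q)\geq e^{h(q)}$.
  \item At a generic point of $H$ the number $f(y):=f(y_{x^\pm})$ is finite, and
    $y_{x^+}=y_{x^-}+\xi\log f(y)$.
  \item The first moment $\sum_m|m|\,c_m(q,x)e^{\langle y_x,m\rangle}$ is bounded
    uniformly in $x$, for each $q$. The first moment of each $f_x$ at $y$ is finite.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  Put $u(p):=\log\chi(\theta_p)$. It is subadditive on each cone, and
  $u\leq O(\varphi)$. Call a maximal cone \defn{tame} if also $u\geq-O(\varphi)$ on it.

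  {\em Some cone is tame.} Let $q_0,\ldots,q_k$ be the contact orders of the balanced
  curve, with $q_0$ at the corner. Take an $N$-fold cover that is totally ramified at
  that puncture and unramified at the others. It is again balanced, so it deforms to a
  general domain and through a general point. Hence
  $$ \chi(\theta_{Nq_0})\prod_{i\geq1}\chi(\theta_{q_i})^N\geq
  \tr\Big(\theta_{Nq_0}\prod_{i\geq1}\theta_{q_i}^N\Big)\geq1, $$
  and $u(Nq_0)\geq-O(N)$. A linear lower bound along an interior ray of a cone extends,
  by subadditivity, to the whole cone. So it holds on the cone of the corner, and then
  on any maximal cone of $\Sigma$ whose interior meets that one.

  {\em The function $h$ on a tame cone $\sigma$.} By subadditivity, $u(p)/N\to h(x)$ as
  $p/N\to x$, locally uniformly in the interior of $\sigma$. Here $h$ is convex and
  homogeneous, it extends continuously to $\sigma$, and $u\geq h$. Let $x$ be a generic
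  point where $h$ is differentiable, and $F$ a finite set of exponents. For $p$ far along
  $x$, proposition \ref{prop:local}(1) gives
  $$ \sum_{m\in F}c_m(q,x)\,e^{u(p+m)-u(p)}\leq\chi(\theta_q). $$
  Average over the integer points of $NO$, where $O$ is a small ball around $x$. The
  average of $u(p+m)-u(p)$ telescopes, and tends to the average of $\partial_mh$ over $O$.
  Apply Jensen's inequality, shrink $O$, and enlarge $F$. We get
  $\theta_{q,x}(dh_x)\leq\chi(\theta_q)$.

  Now let $x$ be any site in $\sigma$, and $y$ any limit of such differentials $dh_{x'}$
  as $x'\to x$. By Fatou's lemma $\theta_{q,x}(y)\leq\chi(\theta_q)$ for all $q$. The left
  side is a nonnegative character. By the minimality of $\chi$, equality holds for
  $q\in Q$, hence for all $q$. For the same reason $y$ minimizes $W_x$. This function is
  strictly convex, so $y$ is unique.

  {\em Every cone is tame.} Limits $y$ as above certainly exist in the interior of
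  $\sigma$. Suppose that $x=x^-$ is on a slab, with $\sigma'$ on the other side. By
  proposition \ref{prop:local}(1,4), $z^q$ occurs in $\theta_{q,x^-}$ for all $q$ in
  $\sigma\cup\sigma'$. So near $x$, the $dh_{x'}$ are bounded above on generators of
  $\sigma\cup\sigma'$. They are bounded below on $x'$, and $x$ is interior to
  $\sigma\cup\sigma'$. Hence they are bounded, and $y$ exists. Then
  $\chi(\theta_q)=\theta_{q,x^-}(y)\geq e^{\langle y,q\rangle}$ for $q\in\sigma'$, so
  $\sigma'$ is tame. By connectedness this proves (1).

  For (3), note that $W_{x^-}$ contains $z^qf^{\xi(q)}$ for some $q\in Q$ with $\xi(q)>0$.
  So $f(y_{x^-})$ is finite. By proposition \ref{prop:local}(4),
  $W_{x^+}(y_{x^-}+\xi\log f)=W_{x^-}(y_{x^-})=\chi(W)$, which identifies $y_{x^+}$. As
  $\xi(x)=0$ and $f(y)\geq1$, the functions $h$ on adjacent cones agree on the slab and are
  convex across it. This gives (2).

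  For (4), the derivative of $W_x(y_x+s\,d\varphi_x)$ at $s=0^+$ is nonnegative. With
  \eqref{eq:pointed}, this bounds the first moment of $W_x$ by
  $2\chi(W)\max_Q\varphi$. The other claims follow, since $\theta_q$ occurs in a power of
  $W$, and $z^qf^{\xi(q)}$ in $W_{x^-}$.
\end{proof}

We now have probability measures on exponents, and multiplicities,
$$ \nu_{q,x}(m):=\frac{c_m(q,x)\,e^{\langle y_x,m\rangle}}{\chi(\theta_q)},\qquad
M(q):=\chi(\theta_q)\,e^{-h(q)}\geq1. $$
In the same way the terms of $f(y)$, divided by their sum, are the law of a random
\defn{bend} $w$. Let $S_k$ be a sum of $k$ independent bends. For an exponent $m$, call
$x^+$ the \defn{incoming} side of $H$ if $\xi(m)\geq0$, and $x^-$ otherwise. Proposition
\ref{prop:local}(4) now reads:
\begin{equation}\label{eq:walk}
  \text{the outgoing exponent has the law of }\ m+S_{|\xi(m)|},
\end{equation}
where $m$ is the incoming one. In particular $\xi(m)$ has the same law on both sides.

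\section{Moments of the exponents}\label{sec:moments}

\subsection{A density bound}

\begin{Lemma}\label{lem:density}
  For each site $x$ and each $m\in\Lambda_x$, we have $\sum_qM(q)\,\nu_{q,x}(m)\leq1$.
\end{Lemma}

\begin{proof}
  We first need a quantity to induct on. For each slab choose $f_1,f_2\in\calO(U)$ such
  that $\psi_{f_1}-\psi_{f_2}$ vanishes on the slab and changes sign across it. (Take
  $f_1/f_2$ to be a monomial at a corner, or a coordinate along a one-dimensional stratum.)
  Let $\wt\varphi\in\calC$ be the sum of $\varphi$ and all the $\max(\psi_{f_1},\psi_{f_2})$.
  If $\xi(m)=k>0$ and $w$ is an exponent of $f^k$, then
  \begin{equation}\label{eq:strict}
    d\wt\varphi_{x^+}(m-w)\geq d\wt\varphi_{x^-}(m),
    \quad\text{strictly if $H$ is a slab or $w\neq0$.}
  \end{equation}
  Off the slabs, strictness comes from \eqref{eq:inward}. On a slab, apply proposition
  \ref{prop:local}(4) to whichever $\psi_{f_i}$ is larger at $x^-$; it is strictly smaller
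  at $x^+$.

  Restrict the sum in the lemma to a finite set of $q$, and call it
  $$ V_m(x)=e^{\langle y_x,m\rangle}\sum_qc_m(q,x)\,e^{-h(q)}. $$
  It vanishes when the integer $d\wt\varphi_x(m)$ is large. We prove $V_m(x)\leq1$ by
  downward induction on that integer. By taking limits, it suffices to treat generic $x$.

  Follow the ray $x+tm$, $t\geq0$. It meets rational hyperplanes only at their generic
  points. The factor $e^{\langle y,m\rangle}$ is nondecreasing along it, by the convexity of
  $h$. The other factor changes at only finitely many walls in the maximal cone of $x$. At
  such a wall, crossed from $x'^-$ to $x'^+$, \eqref{eq:walk} gives
  $$ V_m(x'^-)=\EE\,V_{m-S_{\xi(m)}}(x'^+). $$
  By \eqref{eq:strict} and induction, the values on the right are at most $1$ when
  $S_{\xi(m)}\neq0$, and all of them are if the wall is a slab. So if the ray reaches a slab
  we are done, and otherwise $V_m(x)\leq\max(1,V_m(x+tm))$ for large $t$. In that case $m$
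  lies in the cone of $x$, and proposition \ref{prop:local}(3) gives
  $V_m(x+tm)\leq e^{\langle y,m\rangle-h(m)}\leq1$.
\end{proof}

\subsection{A divergence inequality}

The Hessian of $h$ is a positive semidefinite matrix of measures on $B^\circ$. Since $h$ is
differentiable at generic points, its jump part is carried by the rational hyperplanes. Write
$D^2_ch$ for the remaining part. Let $\vol_H$ be the measure on $H$ with
$\vol=d\xi\cdot\vol_H$, so that $|\xi|\vol_H$ is comparable to area. Our reference for functions
of bounded variation is \cite[Chapter 3]{AFP}.

Fix $q$ and $s>0$, and define
$$ \rho_m(x):=e^{s\,d\varphi_x(m)}\,\nu_{q,x}(m),\qquad J(x):=\sum_m\rho_m(x)\,m. $$
By \eqref{eq:pointed}, every moment of $\rho$ is bounded uniformly in $x$. At a generic point of
$H$ write $d\varphi_{x^+}-d\varphi_{x^-}=\kappa\,\xi$, and put
$$ \lambda_s:=\log f(y)+s\kappa-\log f(y+s\,d\varphi). $$
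The last inequality in proposition \ref{prop:local}(4) says that $d\varphi(w)\leq\kappa$ for each
bend $w$, so $\lambda_s\geq0$.

\begin{Lemma}\label{lem:div}
  On $B^\circ$, the divergence of $J$ is the nonnegative measure
  $$ \dv J=\sum_m\rho_m\,D^2_ch(m,m)+\sum_H\sum_m
  |\xi(m)|\big(1-e^{-|\xi(m)|\lambda_s}\big)\rho_m^{\rm in}\,\vol_H, $$
  where $\rho_m^{\rm in}$ is the value on the incoming side. Moreover
  \begin{equation}\label{eq:flux}
    \int_{B^\circ\cap\{\varphi\leq1\}}(1-\varphi)\,\dv J=\int_{\varphi\leq1}d\varphi(J)\,\vol.
  \end{equation}
\end{Lemma}

\begin{proof}
  Each $\rho_m$ is a step function times the exponential of $\partial_m(h+s\varphi)$. By the chain
  rule,
  $$ \partial_m\rho_m=\rho_m\,D^2_ch(m,m)+
  \sum_H\xi(m)\big(\rho_m(x^+)-\rho_m(x^-)\big)\vol_H. $$
  Let $j=\log f(y)+s\kappa$, so that $d(h+s\varphi)$ jumps by $j\xi$. Proposition
  \ref{prop:local}(4) gives two facts about the exponents with $\xi(m)=k$. Their total outgoing
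  mass is $e^{-|k|\lambda_s}$ times their total incoming mass. Also, as $f$ has constant term at
  least $1$, each $\rho_m^{\rm out}\geq e^{-|k|j}\rho_m^{\rm in}$. Together these give
  $$ \sum_m|\xi(m)|\,\big|\rho_m(x^+)-\rho_m(x^-)\big|\leq
  2j\sum_m\xi(m)^2\rho_m^{\rm in}=O(j|\xi|^2). $$
  The measure $\sum_Hj|\xi|^2\vol_H$ is dominated by the Hessian of $h+s\varphi$, so is locally
  finite. We may therefore sum over $m$, and the first fact gives the formula.

  For \eqref{eq:flux}, integrate by parts against $\max(1-\varphi,0)$ times a cutoff around the cones
  of codimension two. At scale $\epsilon$ the cutoff has gradient $O(1/\epsilon)$ on a set of volume
  $O(\epsilon^2)$. Since $J$ is bounded, its contribution vanishes in the limit.
\end{proof}

\subsection{Bounding the exponents and the bends}

The next proof is where finite generation of $R$ is essential.

\begin{Proposition}\label{prop:moments}
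  \begin{enumerate}
  \item There is a constant $C$ with $\sum_m|m|\,\nu_{q,x}(m)\leq C\varphi(q)$ for all $q$ and all
    sites $x$.
  \item $\sum_{\varphi(q)\leq N}M(q)=O(N^n)$.
  \item $D^2_ch=0$, and
    $\displaystyle\sum_H\int_{\varphi\leq1}\min\big(1,\ |\xi|\,\EE|w|\big)\,|\xi|\vol_H<\infty$.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  (1) Let $v_q(x)$ be the mean of $\nu_{q,x}$. The right side of \eqref{eq:flux} is nonnegative.
  Letting $s\to0$ gives $\int_{\varphi\leq1}d\varphi(v_q)\vol\geq0$. By \eqref{eq:pointed},
  $$ \int_{\varphi\leq1}|v_q|\,\vol\leq2\varphi(q)\,\vol\{\varphi\leq1\}. $$
  Now write $\theta_q$ as a polynomial in the $\theta_p$, $p\in Q$. Expand at $x$, and differentiate at
  $y_x$. The values $\theta_{p,x}(y_x)=\chi(\theta_p)$ do not depend on $x$. So the Leibniz rule
  expresses $v_q$ as a linear combination of the $v_p$, $p\in Q$, with {\em constant} coefficients.

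  Thus all the $v_q$ lie in one finite-dimensional space of bounded vector fields. On that space the
  $L^1$ and $L^\infty$ norms are equivalent. So $|v_q|=O(\varphi(q))$ almost everywhere, and
  \eqref{eq:pointed} gives the claim for almost every $x$. Fatou's lemma extends it to every site.

  (2) By (1), each $\nu_{q,x}$ with $\varphi(q)\leq N$ puts mass at least $\frac12$ on the $O(N^n)$
  exponents with $|m|\leq2CN$. Sum lemma \ref{lem:density} over these.

  (3) Let $\nu_x$ be the average of the $\nu_{q,x}$ with $\varphi(q)\leq N$. At every site it has first
  moment $O(N)$, and by lemma \ref{lem:density} it gives each exponent mass $O(N^{-n})$. So there are
  $r,\epsilon>0$ such that for all large $N$, all sites $x$, and all real covectors $\eta\neq0$,
  $$ \nu_x\{|m|>rN\}\leq\tfrac18,\qquad\nu_x\{|\eta(m)|<\epsilon N|\eta|\}\leq\tfrac14. $$
  Take $s=1/N$, so that $e^{s\,d\varphi(m)}\geq e^{-r}$ when $|m|\leq rN$. Average \eqref{eq:flux} over
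  $q$. The right side is $O(N)$. On the left, take $\eta$ to be a top eigenvector of $D^2_ch$ in the first
  term of $\dv J$, and $\eta=\xi$ in the second. Since $\xi(m)$ has the same law on both sides of $H$, the
  exponents with $|m|\leq rN$ and $|\xi(m)|\geq\epsilon N|\xi|$ have incoming mass at least $\frac12$. We
  obtain
  $$ N^2\,|D^2_ch|\{\varphi\leq\tfrac12\}+N\sum_H\int_{\varphi\leq1/2}
  \min\big(1,N|\xi|\lambda_{1/N}\big)\,|\xi|\vol_H=O(N). $$
  Let $N\to\infty$. Off the slabs, $N\lambda_{1/N}\to-\EE\,d\varphi(w)=\EE|w|$ by \eqref{eq:inward}. There
  are only finitely many slabs. So Fatou's lemma and homogeneity finish the proof.
\end{proof}

\section{Developing the skeleton}\label{sec:develop}

\subsection{Parallel transport}

Consider a segment in a convex affine chart of $B^\circ$, with generic endpoints. Call it \defn{good} if
\begin{itemize}
\item it meets rational hyperplanes only at their generic points,
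\item the sum of $|\xi|\,\EE|w|$ over its crossings is finite, and
\item along it, $y$ has bounded variation and is a constant plus the sum of its jumps.
\end{itemize}
Almost every segment is good. Indeed, a random segment crosses a piece of hyperplane with probability at most
a constant times its area. So the second condition follows from proposition \ref{prop:moments}(3), given
that each $\EE|w|$ is finite. The third follows from $D^2_ch=0$ by slicing \cite[\S3.11]{AFP}. A
\defn{good path} is a concatenation of good segments.

To a crossing from $x^+$ to $x^-$ attach the transvection
$$ m\mapsto m+\xi(m)\,\EE w, $$
and to the opposite crossing its inverse. Along a good path $\gamma$ from $x$ to $x'$, the ordered product of
these converges absolutely. It gives a linear map
$L_\gamma\colon\Lambda_x\otimes\RR\to\Lambda_{x'}\otimes\RR$ that preserves volume.

\begin{Lemma}\label{lem:transport}
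  Let $\varphi(q_N)=O(N)$, and let $\gamma$ be a good path from $x$ to $x'$. If the law of $m/N$ under
  $\nu_{q_N,x}$ converges to $\bar\nu$, then its law under $\nu_{q_N,x'}$ converges to $(L_\gamma)_*\bar\nu$.
\end{Lemma}

\begin{proof}
  We may assume that $\gamma$ is a segment. Let $L(t)$ be the transport up to time $t$, and $\Phi$ a smooth
  function with compact support. Then
  $$ g_N(t):=\sum_m\Phi\big(L(t)^{-1}m/N\big)\,\nu_{q_N,\gamma(t)}(m) $$
  is a finite sum of smooth functions of $L$, $y$ and the $c_m$, each of which changes only by jumps. So
  $g_N(1)-g_N(0)$ is the sum of the jumps of $g_N$.

  By \eqref{eq:walk}, the jump at a crossing is at most a constant times
  $$ \tfrac1N\,\EE\,|S_k-k\,\EE w|,\qquad k=|\xi(m)|. $$
  Here $k$ is random, with $\EE k=O(|\xi|N)$ by proposition \ref{prop:moments}(1). So this bound is
  $O(|\xi|\,\EE|w|)$, which is summable over the crossings. At each crossing it tends to $0$, because for
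  nonrandom $k$ the law of large numbers gives $\EE|S_k-k\,\EE w|=o(k)$. By dominated convergence,
  $g_N(1)-g_N(0)\to0$. No mass escapes, again by proposition \ref{prop:moments}(1).
\end{proof}

For generic $x$ let $\lfloor Nx\rfloor$ be a nearest integer point to $Nx$. Call $x$ \defn{typical} if almost
every segment from $x$ is good, and $\liminf_NM(\lfloor Nx\rfloor)<\infty$. By proposition
\ref{prop:moments}(2) and Fatou's lemma, almost every point is typical. Any two typical points are joined by a
good path.

\begin{Lemma}\label{lem:atom}
  For each typical $x$ there is a constant $C_x$ with the following properties. Let $\gamma$ be a good path from
  $x$ to $x'$.
  \begin{enumerate}
  \item $|L_\gamma x|\leq C_x$.
  \item For fixed $x'$, the vector $L_\gamma x$ takes at most $C_x$ values as $\gamma$ varies.
  \item $d\psi_{x'}(L_\gamma x)\leq\psi(x)$ for every $\psi\in\calC$.
  \end{enumerate}
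\end{Lemma}

\begin{proof}
  Let $q_N=\lfloor Nx\rfloor$, along a subsequence on which $M(q_N)$ is bounded. Since $h$ is Lipschitz near $x$
  and $h(x)=\langle y_x,x\rangle$, we have $\langle y_x,q_N\rangle-h(q_N)=O(1)$. Also $c_{q_N}(q_N,x)\geq1$. Hence
  $$ \nu_{q_N,x}(q_N)\geq e^{\langle y_x,q_N\rangle-h(q_N)}/M(q_N)\geq a $$
  for some $a>0$. Pass to a further subsequence on which the law of $m/N$ converges. The limit has an atom of mass
  at least $a$ at the vector $x$.

  By lemma \ref{lem:transport}, the limit at $x'$ has an atom of mass at least $a$ at $L_\gamma x$. That limit is a
  probability measure which does not depend on $\gamma$, giving (2). Its first moment is at most $C\varphi(x)$,
  giving (1). By proposition \ref{prop:local}(2) it is supported where $d\psi_{x'}\leq\psi(x)$, giving (3).
\end{proof}

\subsection{The developing map}

\begin{Theorem}\label{thm:develop}
  Let $U$ be an affine log Calabi--Yau variety of dimension $n$, with a balanced curve through a corner. There are
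  a finite group $G\leq O(n)$ and a homogeneous map $\pi\colon\RR^n\to\Sk(U)$ that induces a bi-Lipschitz
  homeomorphism $\RR^n/G\to\Sk(U)$. For each $\psi\in\calC$, the function $\psi\circ\pi$ is convex.
\end{Theorem}

\begin{proof}
  Fix a typical $x_0$. Let $V=\Lambda_{x_0}\otimes\RR$, and let $G\leq GL(V)$ be the group of transports around good
  loops at $x_0$. A \defn{developed point} is a vector $L_\gamma^{-1}x\in V$, where $\gamma$ is a good path from $x_0$
  to a typical point $x$.

  The transvection at a point fixes the position vector of that point. So along a good segment
  $L(t)^{-1}\gamma(t)$ has no jumps, and
  \begin{equation}\label{eq:dev}
    L(t)^{-1}\gamma(t)=\gamma(0)+\int_0^tL(\tau)^{-1}\dot\gamma\,d\tau.
  \end{equation}
  For almost every direction $e$ at $x_0$ and almost every small $t$, this gives a developed point $x_0+te+o(t)$. So
  the developed points span $V$. By lemma \ref{lem:atom}(2) they have finite $G$-orbits, so $G$ is finite. Give $V$ a
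  $G$-invariant inner product. Applying lemma \ref{lem:atom}(1) to a basis of developed points, we see that the
  $L_\gamma$ are uniformly bounded, over all good paths from $x_0$. They preserve volume, so their inverses are
  uniformly bounded too.

  For typical $x$ put $\delta(x):=[L_\gamma^{-1}x]\in V/G$. By \eqref{eq:dev} this is Lipschitz on each maximal cone,
  and locally across each slab. So it extends to each closed maximal cone, and the extensions agree on the slabs. They
  then agree on all faces, by the connectedness recalled in \S\ref{ssec:convex}. We get a Lipschitz map
  $\delta\colon B\to V/G$. It is homogeneous, since radial segments have trivial transport.

  For $\psi\in\calC$ define
  $$ F_\psi(m):=\sup_\gamma\,d\psi_{x'}(L_\gamma m),\qquad m\in V, $$
  where $\gamma$ runs over the good paths from $x_0$, and $x'$ is the endpoint of $\gamma$. This function is convex,
  Lipschitz and $G$-invariant. For typical $x$, lemma \ref{lem:atom}(3) gives $F_\psi(\delta x)\leq\psi(x)$, and a path
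  ending at $x$ gives equality. Hence $F_\psi\circ\delta=\psi$ on $B$. Taking $\psi=\psi_1,\ldots,\psi_s$ shows that
  $\delta$ is a bi-Lipschitz embedding. In particular its image is closed.

  It remains to see that $\delta$ is onto. Let $\Omega\subseteq V/G$ be the set of free orbits that are not in
  $\delta(B\setminus B^\circ)$. The free orbits form a connected $n$-manifold, and we have removed a closed set of
  Hausdorff dimension at most $n-2$. So $\Omega$ is connected and dense. The set
  $\delta(B)\cap\Omega=\delta(B^\circ)\cap\Omega$ is closed in $\Omega$. It is open by invariance of domain, and
  nonempty because $\delta(B)$ has positive measure. So it is all of $\Omega$, and $\delta$ is onto.

  Let $\pi$ be the composite of $V\to V/G$ with $\delta^{-1}$. Then $\psi\circ\pi=F_\psi$.
\end{proof}

\section{Back to the dual complex}\label{sec:proofs}

\subsection{Removing the extra factor}

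\begin{proof}[Proof of theorem \ref{thm:quotient}]
  Let $B$ now be the cone over the dual complex of $(X,D)$, and $n=\dim X$. By \S\ref{sec:affine}, theorem
  \ref{thm:develop} applies to a variety $U^\sharp$ with skeleton $B\times\RR^K$. We get
  $\pi\colon\RR^{n+K}\to B\times\RR^K$, a finite group $G^\sharp$, and a piecewise linear embedding $\Psi$ of
  $B\times\RR^K$ such that the components of $F=\Psi\circ\pi$ are convex.

  Among the points over $0\times\RR^K$, consider one whose stabilizer $G\leq G^\sharp$ has the least order. Nearby points
  over $0\times\RR^K$ have the same stabilizer. So on an open subset of $\RR^K$, the map $e\mapsto(0,e)$ lifts to a
  bi-Lipschitz embedding $\iota$ into the fixed space of $G$. Choose $e$ there such that $\iota$ is differentiable at
  $e$, and such that the directional derivative of $\Psi$ at $(0,e)$ has the form
  $$ \Psi'(b,\epsilon)=\Psi'(b,0)+\ell(\epsilon),\qquad\ell\text{ linear}. $$
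  Almost every $e$ will do. Let $S$ be the image of $d\iota_e$, a $K$-dimensional subspace fixed by $G$.

  Being convex, $F$ has a directional derivative $F'$ at $\iota(e)$, with sublinear components. Since $\Psi$ is a
  piecewise linear embedding, $\pi$ has a directional derivative $\pi'$ there too, and $F'=\Psi'\circ\pi'$. As a limit of
  rescalings of $\pi$, it induces a homogeneous bi-Lipschitz homeomorphism $\RR^{n+K}/G\to B\times\RR^K$.

  We have $\pi'(d\iota_e\,\epsilon)=(0,\epsilon)$, so $F'$ is linear on $S$. A sublinear function that is linear on a
  subspace is additive along it. So $F'(m+d\iota_e\,\epsilon)=F'(m)+\ell(\epsilon)$, and as $\Psi'$ is injective,
  $$ \pi'(m+d\iota_e\,\epsilon)=\pi'(m)+(0,\epsilon). $$
  Dividing by these translations gives a homogeneous bi-Lipschitz homeomorphism $S^\perp/G\to B$. Now pass to the spaces
  of rays.
\end{proof}

\subsection{The normal crossings case}

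A \defn{rotation} is an orthogonal map whose fixed space has codimension two. The theorem of Mikha\^ilova and Lange
\cite{La} says that if a finite group $G\leq O(n)$ is generated by rotations, then $\RR^n/G$ is PL homeomorphic to
$\RR^n$. In that case $S^{n-1}/G$, the link of the origin, is a sphere.

\begin{proof}[Proof of theorem \ref{thm:sphere}]
  For $n=2$ the dual complex is a connected closed $1$-manifold, so assume $n\geq3$. We have just found a bi-Lipschitz
  homeomorphism $B\cong\RR^n/G$, and we show that $G$ is generated by rotations. It contains no reflection, since $B$ is a
  manifold without boundary away from codimension two.

  Every stratum of $(X,D)$, including $X$, is smooth and carries a maximal anticanonical sncd. It is rationally connected
  \cite[\S2]{KX}, hence simply connected. If it has dimension at least $3$, then its fundamental group surjects onto that
  of its dual complex \cite[Theorem 2(3)]{KX}. So $\Delta(D)$ is simply connected, and so is the link of each face of
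  codimension at least $3$.

  Let $B'$ be the complement in $B$ of the cones of codimension at least $3$, a PL manifold. It is homotopy equivalent to
  the dual $2$-skeleton of $\Delta(D)$. One builds $\Delta(D)$ from that skeleton by coning off simply connected links, which
  does not change the fundamental group. So $B'$ is simply connected.

  Let $Z\subset\RR^n$ be the union of the preimage of $B\setminus B'$ and the fixed spaces of codimension at least $3$ of
  elements of $G$. It is closed, of Hausdorff dimension at most $n-3$. So $\RR^n\setminus Z$ is connected, and by general
  position in $B'$, the quotient $(\RR^n\setminus Z)/G$ is simply connected. Let $G_0\trianglelefteq G$ be the subgroup
  generated by the rotations. It contains the stabilizer of each point outside $Z$. Hence
  $(\RR^n\setminus Z)/G_0\to(\RR^n\setminus Z)/G$ is a connected covering of degree $[G:G_0]$, and $G=G_0$.
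\end{proof}

\subsection{What remains}

Question 4 of \cite{KX} asks for more than theorem \ref{thm:quotient} gives. It allows non-maximal pairs, fractional
coefficients, higher index, and singularities away from the boundary. It also asks for a PL homeomorphism, where ours is
bi-Lipschitz. We do not settle these cases, nor the orbifold variant suggested at the end of \cite{Kn}, where the orbifold
points lie off the boundary. Note that \S\S\ref{sec:theta}--\ref{sec:develop} rest on the positivity and convexity in
theorem \ref{thm:KWY}. A version of that theorem for affine varieties with canonical singularities seems the natural next
step.

\end{document}
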